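\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
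\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathsf s}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\fr}[1]{\langle #1\rangle_{\rm fr}}

\title{Airy large deviations at the spectral edge of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the large deviation rates of the Airy$_1$ point process govern the spectral edge of a uniformly random $d$-regular graph on $N$ vertices, for every fixed $d\ge3$. For $1\ll k\le N^{1/4-\fa}$ we compute, at speed $k^2$, the Laplace functional of the edge eigenvalues for every convex potential that vanishes in the bulk, with or without a hard wall. The lower tail rate function of the half-space KPZ equation is one of the resulting rates.

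As a consequence, the Tracy--Widom left tail $\exp(-(1+o(1))s^3/24)$ holds for the second eigenvalue throughout $1\ll s\le N^{1/6-\fa}$. This determines the logarithmic asymptotics of the proportion of $d$-regular graphs that beat the Ramanujan bound by any margin between $N^{-2/3}$ and $N^{-1/2-\fa}$. The proof rests on a local law that survives exponential tilting.
\end{abstract}

\section{Introduction}

The Airy$_\beta$ point process is the limit of the largest eigenvalues of the Gaussian $\beta$-ensemble \cite{RRV}. Displacing about $k$ of its points by a distance of order $k^{2/3}$ has probability $\exp(-\Theta(k^2))$, and events of this kind determine the lower tail of the KPZ equation \cite{CG,CGKLT}. Tsai \cite{Tsa} computed the exponential moment needed for that application. Zhong proved large deviation bounds for the empirical measure \cite{Zho1}, and later a full large deviation principle \cite{Zho2}. Quastel and Rodriguez \cite{QR} extended the principle to the Airy line ensemble.

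These results rely on an explicit eigenvalue density, on the stochastic Airy operator, or on an exact diffusion. The Airy process, however, is also the limit of many models with no such structure, and one would like to know whether its large deviations are equally universal. Convergence in distribution does not answer this, because it does not see events of probability $e^{-k^2}$. For Gaussian $\beta$-ensembles the gap was closed in \cite{Zho1} by an exponentially accurate coupling of tridiagonal matrices. Here we treat a model that has no such coupling and only a bounded number of random entries in each row.

Fix $d\ge 3$ and put $q=d-1$. Let $A$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $N$ vertices, with $dN$ even. Let
\[
z_0:=d/\sqrt q=\lambda_1\ge\lambda_2\ge\dots\ge\lambda_N
\]
be the eigenvalues of $H=A/\sqrt q$. A non-bipartite graph is Ramanujan if $\max\{\lambda_2,-\lambda_N\}\le2$. Friedman \cite{Fri} proved that this maximum is $2+o(1)$ with high probability. Building on the local laws of \cite{BHY,HY}, Huang, McKenzie and Yau \cite{HMY} proved that
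\[
(\cA N)^{2/3}(\lambda_{i+1}-2),\quad i\ge1,\qquad \cA:=\frac{d(d-1)}{(d-2)^2},
\]
converge to the Airy$_1$ process; see also \cite{BH}. Their error is $O(N^{-c})$, which determines $\mathbb P(\lambda_2\le2-s(\cA N)^{-2/3})$ only for $s=O((\log N)^{1/3})$. Graphs lying strictly inside the Ramanujan bound are studied by Cohen and Maor \cite{CM}. For tail estimates in other matrix models, see \cite{LR} on $\beta$-ensembles and \cite{EX} on Wigner matrices.

The following definition introduces our potentials and their rates.

\begin{definition}
A function $f:\R\to[0,\infty]$ is \emph{admissible} if $f=h$ on $(-\infty,e]$ and $f=\infty$ on $(e,\infty)$, where $e\in(-\infty,\infty]$ and $h:\R\to[0,\infty)$ is convex and vanishes near $-\infty$. We set
\begin{equation}\label{rate}
\fp(f):=\min_{b\in\R}\Big\{\frac{b^2}8+\frac1\pi\int_0^\infty f(b-\xi^2)\,d\xi\Big\},\qquad I(f):=\int_0^\infty\fp(f(\cdot-t))\,dt.
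\end{equation}
\end{definition}

Throughout, $\fa\in(0,1/10)$ is fixed and $k=k_N$ satisfies
\begin{equation}\label{range}
k\to\infty,\qquad k\le N^{1/4-\fa}.\qquad\text{We put }\eps:=\Big(\frac k{\cA N}\Big)^{2/3}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{Main1}
For all admissible $f_+$ and $f_-$,
\[
\lim_{N\to\infty}\frac1{k^2}\log\E\exp\Big(-k\sum_{i=2}^N\Big[f_+\Big(\frac{\lambda_i-2}\eps\Big)+f_-\Big(\frac{-\lambda_i-2}\eps\Big)\Big]\Big)=-I(f_+)-I(f_-).
\]
\end{theorem}

\begin{remark}
Formula (\ref{rate}) is the $\beta=1$ case of the variational problem for the stochastic Airy operator in \cite[Section 1.1]{Tsa}, written for a general potential; see also \cite{KL}. For $f(x)=\frac12(x+\zeta)_+$ with $\zeta>0$, one finds $\partial_\zeta^2I=(\sqrt{1+\pi^2\zeta}-1)/(2\pi^2)$. Hence $I(f)=\frac12\Phi_-(-\zeta)$, where
\[
\Phi_-(z)=\frac4{15\pi^6}(1-\pi^2z)^{5/2}-\frac4{15\pi^6}+\frac{2z}{3\pi^4}-\frac{z^2}{2\pi^2}.
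\]
This is the lower tail rate function of the half-space KPZ equation with boundary parameter $-1/2$ \cite[Corollary 1.3]{Tsa}.
\end{remark}

A hard wall gives the left tail of the extreme eigenvalues.

\begin{theorem}\label{Main2}
Let $s=s_N\to\infty$ with $s\le N^{1/6-\fa}$. Then
\begin{align*}
\mathbb P\big(\lambda_2\le2-s(\cA N)^{-2/3}\big)&=\exp\big(-(1+o(1))s^3/24\big),\\
\mathbb P\big(\max\{\lambda_2,-\lambda_N\}\le2-s(\cA N)^{-2/3}\big)&=\exp\big(-(1+o(1))s^3/12\big).
\end{align*}
The first estimate also holds with $-\lambda_N$ in place of $\lambda_2$.
\end{theorem}

\begin{remark}
Equivalently, for $N^{-2/3}\ll\eps\le N^{-1/2-\fa}$, the proportion of $d$-regular graphs whose nontrivial eigenvalues lie in $[-2+\eps,2-\eps]$ is $\exp(-(1+o(1))\cA^2N^2\eps^3/12)$. The proof does not use the results of \cite{BHY,HY,HMY}. Letting $s\to\infty$ slowly, it therefore gives another proof that a positive proportion of $d$-regular graphs are Ramanujan.
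\end{remark}

\begin{remark}
We expect the exponent $1/6$ to be optimal for $-\lambda_N$, but we do not prove this. Planting of order $\eps N$ triangles should move the left edge inward by $\eps$, at a cost of order $\eps N\log N$. This is smaller than $N^2\eps^3$ once $\eps$ exceeds $N^{-1/2}$ by a logarithmic factor. We also make no claim about potentials that reward outliers. Small dense subgraphs create outliers with polynomially small probability, so the Airy rate should fail in that direction.
\end{remark}

The proof has three components.

\paragraph{Step 1}\textbf{Regularizing the tilt.} We replace the exponent in Theorem \ref{Main1} by a minorant that changes by $o(1)$ under every switching. The minorant equals the original statistic on graphs with delocalized eigenvectors. The bound on its increments is of order $N\eps^2$, which is the source of the restriction (\ref{range}).

\paragraph{Step 2}\textbf{A local law under the tilted measure.} We prove delocalization for \emph{every} measure whose weights vary slowly under switchings. Nothing about the tilted spectrum is needed beforehand. Switching the boundary of a ball is an idea of \cite{BHY}. We combine it with a maximum principle for the non-backtracking resolvent, and we get stability from a crude spectral gap.

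\paragraph{Step 3}\textbf{A loop equation with a potential.} One switching yields an approximate loop equation for the tilted measure. It shows that no eigenvalue crosses the wall, and it gives the derivative of the partition function under translation of the potential. Loop equations from switchings appear in \cite{BHKY,HMY} for the uniform measure. Estimating their high moments follows \cite{BMP,HMY}.

\bigskip

The result of Step 2 may be useful elsewhere. Put
\[
\Lambda:=N^{-\fa},\qquad\fb:=\fa/100,\qquad\fg:=\lfloor\fb\log_qN\rfloor.
\]
Call a probability measure on the $d$-regular graphs of girth at least $\fg$ \emph{slowly varying} if one switching changes the probability of a graph by a factor at most $e^\Lambda$. Let $G(z)=(z-H)^{-1}$, and let $m_d(z)$ be its diagonal entry on the infinite $d$-regular tree.

\begin{theorem}\label{Main3}
For each $\delta\in(0,1)$ there is $c>0$ with the following property. For every $D$, all large $N$ and every slowly varying measure, with probability at least $1-N^{-D}$,
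\[
\max_v|G_{vv}(z)-m_d(z)|\le N^{-c}\quad\text{for all }|\Re z|\le10d,\ N^{-1+\delta}\le\Im z\le10d,
\]
and every unit eigenvector has squared entries at most $CN^{-1+\delta}$.
\end{theorem}

We use the following conventions. We write $Y\lesssim Y'$ for $|Y|\le CY'$. A statement holds \emph{with overwhelming probability} (w.o.p.) if, for each $D$, it holds with probability at least $1-N^{-D}$ for large $N$; its implicit constants may depend on $D$. We write $Y\prec Y'$ if $|Y|\le N^\delta Y'$ w.o.p.\ for every $\delta>0$. We write $Y=O_*(Y')$ if each moment of $|Y|/Y'$ is bounded uniformly in $N$ and the other parameters. The relation $O_*$ implies $\prec$, and is preserved by products and averages. All our ratios are polynomially bounded, so a bound $Y\lesssim Y'$ valid w.o.p.\ implies $Y=O_*(Y')$. Finally, $\theta:=k^{\fc}$, where $\fc>0$ is a constant much smaller than $\fb$. In $\theta^C$, the exponent $C$ is absolute. By (\ref{range}),
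\begin{equation}\label{scales}
k=\cA N\eps^{3/2},\qquad N^{-2/3}\le\eps\le N^{-1/2},\qquad k\sqrt\eps\lesssim N^{-4\fa/3}.
\end{equation}

Section \ref{S2} collects algebraic identities, and Section \ref{S3} proves Theorem \ref{Main3}. Section \ref{S4} regularizes the tilt and removes the girth condition. The loop equation is derived in Section \ref{S5} and analyzed in Section \ref{S6}. Section \ref{S7} proves Theorems \ref{Main1} and \ref{Main2}.

\section{Switchings and the non-backtracking resolvent}\label{S2}

\subsection{Matchings and switchings}

Give each vertex $d$ half-edges, $n=dN$ in total. Write $v(a)$ for the vertex of $a$, and $\dist(a,b)$ for the graph distance between $v(a)$ and $v(b)$. Let $\cM$ be the set of perfect matchings $\sigma$ of the half-edges that give a simple graph. The uniform measure on $\cM$ gives the uniform regular graph. Let $\cG\subseteq\cM$ consist of the matchings of girth at least $\fg$. We regard slowly varying measures as measures on $\cG$, and write $\bar a=\sigma(a)$.

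The \emph{switching at $(a,c)$} replaces the pairs $\{a,\bar a\},\{c,\bar c\}$ by $\{a,c\},\{\bar a,\bar c\}$. A prime refers to the switched matching, and $\Delta Y=Y'-Y$. For $\sigma\in\cG$, call $(a,c)$ \emph{free} if the four endpoints are at mutual distance at least $\fg-1$ after the two edges are deleted. In that case $\sigma'\in\cG$, the pair $(a,\bar a)$ is free for $\sigma'$, and switching there restores $\sigma$. For each $a$, all but $O(q^\fg)$ choices of $c$ are free.

We write $\av\cdot$ for the average over half-edges or over pairs of half-edges, and $\fr\cdot=n^{-2}\sum_{(a,c)\text{ free}}$. The involution just described shows that, for any positive measure $\mu$ on $\cG$ and any function $Y$,
\begin{equation}\label{switch}
\E_\mu\fr{Y(\sigma,a)}=\E_\mu\fr{Y(\sigma',a)\,\mu(\sigma')/\mu(\sigma)}.
\end{equation}
If $\mu$ is slowly varying, a property that holds w.o.p.\ for $\sigma$ also holds w.o.p.\ for all its switchings in $\cG$ simultaneously.

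\subsection{The non-backtracking resolvent}

For $z\notin\R$, let $m$ solve $m+1/m=z$ with $|m|<1$. Put $u=m/\sqrt q$ and $\sqrt{z^2-4}=1/m-m$. Then $m_d=m/(1-u^2)$. We write
\[
\eta=\Im z,\qquad m_N=N^{-1}\tr G,\qquad X=m_N-m_d.
\]
Let $S$ be the permutation matrix of $\sigma$, and let $U$ be the $n\times N$ incidence matrix of half-edges and vertices. Thus $U^{\mathsf T}U=d$ and $U^{\mathsf T}SU=A$. Put $K=UU^{\mathsf T}-1$ and define the symmetric matrix
\begin{equation}\label{Tdef}
T:=(u^{-1}K^{-1}-S)^{-1}=uK+uKST.
\end{equation}
For large $|z|$, $T_{ab}$ is the sum of $u^j$ over the non-backtracking walks with $j$ vertices that enter their first vertex through $a$ and leave their last vertex through $b$. Let $T^0$ be the same sum restricted to $j\le\fg/4$. On $\cG$, each entry of $T^0$ contains at most one term.

Since $K^{-1}=UU^{\mathsf T}/q-1$, the Woodbury formula gives a form of the Ihara--Bass identity \cite{Bass}:
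\begin{equation}\label{TG}
T=-\frac{u(1-uS)}{1-u^2}+\frac{VGV^{\mathsf T}}{\sqrt q\,(1-u^2)},\qquad V:=(1-uS)U.
\end{equation}
It also shows that $\det T^{-1}/\det(z-H)$ does not depend on $\sigma$. As $|u|\le q^{-1/2}$, the entries of $T$ and $G$ can be expressed through each other with bounded coefficients.

If $\sigma'$ agrees with $\sigma$ outside a set $E$ of half-edges, and $T_E$ is the $E\times E$ block of $T$, then
\begin{gather}
T'=T+T_{\cdot E}\,\Delta S\,(1-T_E\Delta S)^{-1}T_{E\cdot},\qquad T'_{E\cdot}=(1-T_E\Delta S)^{-1}T_{E\cdot},\label{pert}\\
\det(z-H')/\det(z-H)=\det(1-T_E\Delta S).\label{detratio}
\end{gather}

We use the local variables
\[
x_a:=T_{aa},\qquad y_a:=T_{a\bar a},\qquad\kappa_a:=y_a+y_a^2-x_ax_{\bar a}.
\]
By (\ref{Tdef}), $x_a=u^2\sum T_{\bar b\bar c}$, where $b,c\ne a$ range over the half-edges at $v(a)$. Likewise $y_b=u\sum T_{\bar c\bar b}$, where $c\ne b$ ranges over the half-edges at $v(b)$. Therefore
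\begin{equation}\label{linear}
x=m^2Bx+u(K-1)y,\qquad B:=KS/q.
\end{equation}
The matrix $B$ is doubly stochastic. Take the trace in (\ref{TG}), using $V^{\mathsf T}V=d(1+u^2)-2mH$, and then average (\ref{linear}). This gives
\[
\av x=\frac{q-1}{d\sqrt q}X,\qquad\av y=\frac{\sqrt{z^2-4}}dX.
\]
Define
\begin{equation}\label{Q}
\cQ:=(z_0^2-z^2)m_N^2-(d-2)zm_N+q=(z_0^2-z^2)X^2-d\sqrt{z^2-4}\,X.
\end{equation}
Then $\av x^2-\av y-\av y^2=\cQ/d^2$. With $x^\circ=x-\av x$ and $y^\circ=y-\av y$, we obtain
\begin{equation}\label{meank}
d^2\av\kappa=-\cQ+O\big(\av{|x^\circ|^2+|y^\circ|^2}\big).
\end{equation}

For a switching at $(a,c)$, let $E=\{a,\bar a,c,\bar c\}$ and
\[
\rho_0:=|\kappa_a|+|\kappa_c|+\max_{i\in\{a,\bar a\},\,j\in\{c,\bar c\}}|T_{ij}|,\qquad\rho:=\rho_0+\max_{i\in E}|x_i^\circ|.
\]
Note that $T^0_E=0$ when $(a,c)$ is free.

\begin{lemma}\label{two}
If $\|T_E\|$ is below a small absolute constant, then $\|T_E\|\lesssim|X|+\rho$ and
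\begin{align*}
\kappa'_a&=T_{ac}+O(\|T_E\|\rho_0),\\
\log\det(1-T_E\Delta S)&=-2(T_{ac}+T_{\bar a\bar c}-\kappa_a-\kappa_c)+O(\|T_E\|\rho).
\end{align*}
\end{lemma}

\begin{proof}
The four $x_i$, the two numbers $\kappa_a,\kappa_c$ and the four cross entries $T_{ij}$ are holomorphic coordinates for $T_E$ near $0$. This gives the first claim.

By (\ref{pert}), the matrix $C=T_E(1+S_ET_E)^{-1}$ is unchanged by the switching, and
\[
\det(1-T_E\Delta S)=\det(1-CS'_E)/\det(1-CS_E).
\]
When the cross entries vanish, $C$ is block diagonal and $C_{a\bar a}=\kappa_a/((1+y_a)^2-x_ax_{\bar a})$. So $\rho_0=0$ if and only if $C$ is diagonal, and in that case $\kappa_a'=0$. If in addition the four $x_i$ are equal, then $C$ is scalar and the determinant ratio is $1$.

The stated main terms are the linear parts at the origin. Each remainder thus vanishes to second order at $0$, and identically on the corresponding linear subspace. The bounds follow.
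\end{proof}

\section{Estimates for slowly varying measures}\label{S3}

In this section $\mu$ is a slowly varying measure on $\cG$, and all estimates are uniform in $\mu$. Let $\|\cdot\|_{\max}$ be the largest absolute entry, and put
\[
\Gamma^2:=\max_b\frac1n\sum_a|T_{ab}|^2\lesssim\frac1N\Big(1+\max_v\frac{|\Im G_{vv}|}\eta\Big).
\]
The inequality follows from (\ref{TG}) and $\sum_w|G_{vw}|^2=|\Im G_{vv}|/\eta$. Let $\cD(\delta)$ be the spectral domain in Theorem \ref{Main3}.

\begin{proposition}\label{local}
Fix $\delta\in(0,1)$ and $\delta'\in(0,1/6]$, and put $\tau=N^{-\min\{\delta,\fb\}/100}$. W.o.p., for all $z\in\cD(\delta)$ we have $\|T-T^0\|_{\max}\le\tau$ and
\begin{equation}\label{decay}
|T_{ab}|\lesssim N^{\delta'}\Gamma+q^{-(1/2-\delta')\dist(a,b)}\qquad\text{for all }a,b.
\end{equation}
\end{proposition}

\subsection{Some preliminary lemmas}

\begin{lemma}\label{edges}
Let $3\le\ell\le\fg$. Let $\mathcal K\subseteq\cM$ consist of the matchings that avoid all cycles shorter than $\ell$ and a prescribed family of cycles of length $\ell$. Consider a probability measure on $\mathcal K$ whose weights change by a factor at most $e^\Lambda$ under a switching. The probability that $t$ prescribed disjoint pairs all occur is at most $\prod_{i<t}e^\Lambda/(n-2i-Cq^\fg)$, provided the denominators are positive.
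\end{lemma}

\begin{proof}
Suppose that the first $i+1$ pairs occur, the last being $\{a,\bar a\}$. Switch at $(a,c)$, where $c$ lies outside these pairs and $\dist(a,c)\ge\fg+2$. There are at least $n-2i-Cq^\fg$ choices. Every new cycle has length greater than $\fg$ or at least $2\ell$, so $\sigma'\in\mathcal K$. It contains the first $i$ pairs and determines $(\sigma,c)$.
\end{proof}

\begin{lemma}\label{gap}
There is $c_d\in(0,z_0-2)$ such that $\max\{\lambda_2,-\lambda_N\}\le z_0-c_d$ w.o.p. On this event, whenever $\|T-T^0\|_{\max}=o(1/\log N)$,
\begin{equation}\label{stable}
\|x^\circ\|_2+\|y^\circ\|_2\lesssim\|\kappa\|_2,\qquad\|x^\circ\|_\infty+\|y^\circ\|_\infty\lesssim\|\kappa\|_\infty\log N.
\end{equation}
\end{lemma}

\begin{proof}
We use a first moment argument of the type in \cite{Bol}. Fix a small $\gamma>0$. Cheeger's inequality \cite{HLW} and Trevisan's inequality \cite{Tre} give $\max\{\lambda_2,-\lambda_N\}\le(1-\gamma^2/2)z_0$, unless one of the following exists, with $t=\lceil(1-\gamma)ds/2\rceil$:
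\begin{itemize}
\item[(a)] a set of $s\le N/2$ vertices that spans at least $t$ edges;
\item[(b)] two disjoint sets of total size $s$ that are joined by at least $t$ edges.
\end{itemize}
Such a configuration contains a cycle, so $s\ge\fg$.

Let $j=ds-2t\le\gamma ds$. The vertex sets can be chosen in $Y=\binom Ns$ ways in case (a), and in $Y=2^s\binom Ns$ ways in case (b). The $2t$ half-edges can be chosen in at most $\binom nj$ ways. Their pairing can be chosen in at most $((2t)!)^{1/2}$ ways in case (a), and in $t!\le2^{-t}((2t+1)!)^{1/2}$ ways in case (b). By Lemma \ref{edges}, each choice has probability at most $e^{o(s)}\big(\binom n{2t}(2t)!\big)^{-1/2}$.

We have $\binom n{2t}\binom nj\ge\binom n{ds}\ge\binom Ns^d$. So the total probability for a given $s$ is at most
\[
e^{o(s)}\,Y^{1-d/2}\,2^{j/2}\binom nj^{3/2}.
\]
Here $Y\ge(2N/s)^{s/2}$ and $\binom nj\le(eN/(\gamma s))^{\gamma ds}$. For small $\gamma$ the bound is at most $(2N/s)^{-s/5}$. Its sum over $s\ge\fg$ is smaller than any power of $1/N$.

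Next let $\Pi=UU^{\mathsf T}/d$, so that $K/q=\Pi-q^{-1}(1-\Pi)$. The gap says that $\|\Pi S\Pi\|\le1-c$ on mean-zero vectors. Hence $K/q$ cannot nearly preserve the norms of both $\xi$ and $SK\xi/q$ when $\xi$ has mean zero. It follows that $\|B^2\|\le1-c'$ on that subspace. There, $(1-m^2B)^{-1}$ has norm $O(1)$ on $\ell^2$. It has norm $O(\log N)$ on $\ell^\infty$, because $\|B^j\|_{\infty}\lesssim\min\{1,\sqrt ne^{-cj}\}$.

Finally, $y_a$ is a holomorphic function of $x_ax_{\bar a}+\kappa_a$. So in either norm $\|y^\circ\|\lesssim\|x\|_\infty\|x^\circ\|+\|\kappa\|$. Inserting this into (\ref{linear}) gives (\ref{stable}).
\end{proof}

The next lemma is a maximum principle for $T$.

\begin{lemma}\label{peak}
Fix $z$ and $\delta'\in(0,1/6]$. W.o.p., the bound $\|T-T^0\|_{\max}\le1/\log N$ implies (\ref{decay}).
\end{lemma}

\begin{proof}
Let $\ell$ be a large constant. Call $(\alpha,\beta)$ a \emph{peak} if $\dist(\alpha,\beta)>\ell$, $|T_{\alpha\beta}|\ge N^{\delta'}\Gamma$, and
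\[
|T_{\alpha'\beta}|\le q^{(1/2-\delta')\ell}|T_{\alpha\beta}|\qquad\text{whenever }\dist(\alpha,\alpha')\le\ell.
\]
Suppose that there is no peak. Starting from an entry that exceeds $N^{\delta'}\Gamma$, we can repeatedly move $\alpha$ by at most $\ell$ and gain the factor $q^{(1/2-\delta')\ell}$, until $\dist(\alpha,\beta)\le\ell$. Since the entries of $T$ are bounded, (\ref{decay}) follows. It remains to show that peaks are unlikely.

Suppose that $\sigma$ satisfies the hypothesis and has a peak. Iterating (\ref{Tdef}) gives $T_{\alpha\beta}=u^\ell\sum_bT_{b\beta}$. The sum is over the $q^\ell$ half-edges through which a walk from $\alpha$ enters a vertex at distance $\ell$. Terms smaller than $\frac12q^{-\ell/2}|T_{\alpha\beta}|$ account for at most half of $|T_{\alpha\beta}|$. Every term accounts for a fraction at most $q^{-\delta'\ell}$. So there are $r=\lceil q^{\delta'\ell}/2\rceil$ half-edges $b_1,\dots,b_r$ with $|T_{b_i\beta}|\ge\frac12q^{-\ell/2}|T_{\alpha\beta}|$.

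Choose $c_1,\dots,c_r$ at distance at least $2\fg$ from each other and from $\alpha$, with $|T_{c_i\beta}|,|T_{\bar c_i\beta}|\le4\Gamma$. By Chebyshev's inequality there are at least $(n/2)^r$ choices. Switch at every $(b_i,c_i)$; each of these switchings is free. Let $E$ be the set of the $4r$ half-edges involved.

The block $T^0_E$ is supported on the pairs $(\bar b_i,\bar b_j)$, where $\Delta S$ vanishes. Thus $(T^0_E\Delta S)^2=0$. The matrix $(1-T_E\Delta S)^{-1}$ is therefore bounded, and its row $b_i$ is within $o(1)$ of the same row of the identity. All entries of $T_{E\beta}$ are $O(|T_{\alpha\beta}|)$. So (\ref{pert}) gives
\[
|T'_{b_i\beta}|\gtrsim N^{\delta'}\Gamma,\qquad\|T'_{\cdot\beta}\|_2\lesssim\sqrt N\,\Gamma.
\]
Hence each $b_i$ lies in a set of size $O(N^{1-2\delta'})$ that is determined by $(\sigma',\beta)$.

Given $\sigma'$, there are $O(N^2)$ choices for $\beta$ and $v(\alpha)$. There are then $O(1)$ choices for the $\bar b_i$ and $O(N^{(1-2\delta')r})$ choices for the $b_i$. These data determine $\sigma$ and the $c_i$. Since $\mu(\sigma)\le e^{r\Lambda}\mu(\sigma')$, the probability of a peak is $O(N^{2-2\delta'r})$. Take $\ell$ large.
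\end{proof}

\subsection{Proof of Proposition \ref{local} and Theorem \ref{Main3}}

We work on the event of Lemma \ref{gap}, and assume the conclusion of Lemma \ref{peak} for $\sigma$ and all its free switchings, at all points of an $N^{-10}$-net of $\cD(\delta)$. By Lipschitz continuity the estimates below extend from the net to $\cD(\delta)$. At $\eta=10d$ the walk expansion gives $\|T-T^0\|_{\max}\lesssim q^{-\fg/8}=o(\tau^2)$. We decrease $\eta$ with $\Re z$ fixed. It suffices to show that the bound $\|T-T^0\|_{\max}\le2\tau$, assumed down to the current point, improves to $O(\tau^{3/2})$.

\paragraph{Step 1}
For a free switching, (\ref{pert}) gives $T'=T^0+T^0\Delta S\,T^0+O(\tau)$. A walk with at most $\fg/2$ vertices uses at most one switched edge, and uses it once. So the main term equals $(T')^0+O(q^{-\fg/8})$. Thus $\sigma'$ also satisfies the hypothesis of Lemma \ref{peak}, and $\Gamma,\Gamma'\lesssim N^{-\delta/2}$. Applying that lemma with $\delta'=\delta/6$, we find that for both $\sigma$ and $\sigma'$
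\begin{equation}\label{far}
\text{all entries at distance at least }\fg/10\text{ are }O(\tau^3).
\end{equation}
Lemma \ref{two} now gives $\kappa'=O(\tau^2)$ on the two new edges. Applying it to the reverse switching gives $\kappa_a=O(\tau^3)$. This holds for every $a$.

\paragraph{Step 2}
By (\ref{stable}) and (\ref{meank}), $\|x^\circ\|_\infty\lesssim\tau^3\log N$ and $\cQ=O(\tau^3)$. Suppose that $|z^2-4|\ge C\tau^3$, with $C$ large. Then (\ref{Q}) forces either $|X|\lesssim\tau^3|z^2-4|^{-1/2}$ or $|X|\gtrsim|z^2-4|^{1/2}$, and these two ranges are disjoint. The first holds at $\eta=10d$. Since $|z^2-4|$ is increasing in $\eta$, it persists by continuity. If $|z^2-4|\le C\tau^3$, then $z_0^2-z^2$ is bounded away from $0$, and (\ref{Q}) gives $|X|\lesssim\tau^{3/2}$ directly. In both cases $\|x\|_\infty\lesssim\tau^{3/2}$.

\paragraph{Step 3}
By (\ref{far}), it remains to treat pairs $\alpha,\beta$ at distance less than $\fg/10$. Take the shortest path between their vertices. Let $\partial$ be the set of half-edges at its vertices whose edges are not on the path. Applying (\ref{Tdef}) on both sides until the path is left gives
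\[
T_{\alpha\beta}-T^0_{\alpha\beta}=\sum_{a,b\in\partial}T^0_{\alpha a}\,T_{\bar a\bar b}\,T^0_{b\beta}.
\]
The sums $\sum_a|T^0_{\alpha a}|$ and $\sum_b|T^0_{b\beta}|$ are bounded by geometric series. For $a=b$ the middle factor is $O(\tau^{3/2})$.

For $a\ne b$, perform a free switching at $(a,c)$. In $\sigma'$ the half-edges $\bar a,\bar b$ are at distance at least $\fg/2$, so $T'_{\bar a\bar b}=O(\tau^3)$. By the girth condition, $T^0_{\bar aE}=0$ and $T^0_{E\bar b}=0$. Hence (\ref{pert}) gives $T_{\bar a\bar b}=O(\tau^2)$. This closes the bootstrap, and (\ref{decay}) follows from Lemma \ref{peak}.

\medskip
By (\ref{TG}), $G_{vv}=m_d+O(\tau)$. A unit eigenvector with eigenvalue $\lambda$ has squared $v$-th entry at most $\eta|\Im G_{vv}(\lambda+i\eta)|$. Taking $\eta=N^{-1+\delta}$ proves Theorem \ref{Main3}.\qed

\subsection{Moment bounds}

From now on $\tau$ denotes the value in Proposition \ref{local} for $\delta=1/20$. For $|z|\le3d$ and $\eta\ge N^{-0.92}$, define
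\[
\omega:=(|z^2-4|+\eps)^{1/2},\qquad\varphi^2:=\frac{|\Im m_N|}{N\eta}+\frac1{(N\eta)^2}+\frac1{N\omega}.
\]
The first term of $\varphi^2$ equals $N^{-2}\|G\|_{HS}^2$. Thus $\av{|T_{ac}|^2}\lesssim\varphi^2$. By delocalization, $\Gamma\prec\varphi$, so (\ref{decay}) gives
\begin{equation}\label{offdiag}
|T_{ac}|\prec\varphi+q^{-\dist(a,c)/2}.
\end{equation}
For a free switching, put $L(z)=\sum_i[\log(z-\lambda_i')-\log(z-\lambda_i)]$. By (\ref{detratio}) and continuity from $\eta=10d$, w.o.p.\ $L$ is the logarithm in Lemma \ref{two}. In particular $|L|\lesssim\min\{\tau,\rho\}$. Since $\Delta m_N=\partial_zL/N$, Cauchy's estimate on the circle of radius $\eta/2$ gives, w.o.p.,
\begin{equation}\label{dm}
|\Delta\varphi|\lesssim|\Delta m_N|\lesssim\frac\tau{N\eta}\le\tau\varphi.
\end{equation}

\begin{lemma}\label{rho}
We have $\av{\rho^2}=O_*(\varphi^2)$. Consequently,
\begin{equation}\label{conseq}
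\fr{|\kappa_a'|^2+|L|^2}=O_*(\varphi^2),\qquad d^2\fr{\kappa_a}=-\cQ+O_*(\varphi^2+q^\fg/N).
\end{equation}
For $|z|\le2d$ and $\eta\ge N^{-0.9}$, also $\fr{|\Delta m_N|^2}^{1/2}=O_*(\varphi/(N\eta))$.
\end{lemma}

\begin{proof}
Let $\cR=1+\av{|\kappa|^2}/\varphi^2$. By (\ref{stable}), $\av{\rho^2}\lesssim\cR\varphi^2$ w.o.p. For a free switching, (\ref{pert}) and (\ref{decay}) with a small $\delta'$ give
\[
\sum_b|\Delta\kappa_b|^2\lesssim1+\max_{i\in E}\sum_b|T_{bi}|^4\lesssim1+N^{1+4\delta'}\Gamma^4\lesssim N\varphi^2.
\]
Here we used $\Gamma\prec\varphi\lesssim N^{-0.04}$. Together with (\ref{dm}), this shows that $\cR'\lesssim\cR$ and $\varphi'\asymp\varphi$ w.o.p.

By Lemma \ref{two}, $\fr{|\kappa_a'|^2}\lesssim\varphi^2(1+\tau^2\cR)$. Apply (\ref{switch}) to $Y=\cR^r|\kappa_a|^2/\varphi^2$. For each $a$, at least half of all $c$ are free. Hence
\[
\E\,\cR^r(\cR-1)\le C_r\,\E\,\cR^r(1+\tau^2\cR)+o(1).
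\]
Induction on $r$ gives $\cR=O_*(1)$. The other claims follow from Lemma \ref{two}, (\ref{meank}) and Cauchy's estimate. For the last one, note that $\varphi$ changes by a bounded factor on the circle.
\end{proof}

\section{Regularization of the tilt and removal of short cycles}\label{S4}

\subsection{The tilted measures}\label{tilts}

Put $r_0=1/\log k$. For each of the two spectral edges we fix the following data, omitting the subscript $\pm$.
\begin{itemize}
\item A smooth nondecreasing function $h$ that vanishes near $-\infty$, is convex on $(-\infty,2]$, and has compactly supported derivative.
\item A wall position $e\in(-\infty,\infty]$. If $e=\infty$, put $W=0$. Otherwise take a sequence $e_N\to e$ and a smooth function $W$ that vanishes on $(-\infty,e_N]$, with
\[
0\le W'\le\theta,\qquad W'=\theta\text{ on }[e_N+r_0,2\theta^2],\qquad W'=0\text{ on }[3\theta^2,\infty),
\]
and $\|W^{(j)}\|_\infty\le C_j\theta^2$ for all $j\ge1$.
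\end{itemize}
On functions of a real variable, a prime denotes the derivative. Let $f_t=(h+W)(\cdot-t)$ for $t\in[0,t_0]$, where the constant $t_0$ is so large that $f_{t_0}=0$ on $(-\infty,1]$. Define
\begin{gather*}
F_\pm(\lambda):=kf_{\pm,t}\Big(\frac{\pm\lambda-2}\eps\Big),\qquad F:=F_++F_-,\qquad\Psi:=\sum_{i\ge2}F(\lambda_i),\\
p_\pm:=\frac\eps{k^2}\sum_i|F_\pm'(\lambda_i)|,\qquad\text{so that}\quad\partial_t\Psi=-k^2(p_++p_-).
\end{gather*}
Let $D(\sigma,\sigma')=\frac14\#\{a:\sigma(a)\ne\sigma'(a)\}$. One switching has $D=1$.

\begin{lemma}\label{lip}
Suppose that all unit eigenvectors of $\sigma\in\cM$ have squared entries at most $\beta\le1$. For every $\sigma'\in\cM$, with $D=D(\sigma,\sigma')$,
\begin{gather}
\sum_{i\le j}(\lambda_i-\lambda_i')_+\lesssim\beta jD\qquad\text{for all }j,\label{lip1}\\
\Psi(\sigma')\ge(1-C\beta DN^\fc/\eps)\,\Psi(\sigma)-DN^{-5}.\label{lip2}
\end{gather}
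The bound (\ref{lip1}) also holds for the eigenvalues of $-H$ and $-H'$.
\end{lemma}

\begin{proof}
Let $P$ project onto the top $j$ eigenvectors of $H$. Then $\|Pe_v\|^2\le\beta j$ for each coordinate vector $e_v$. So the trace norm of $P(H-H')P$ is $O(\beta jD)$. By Lidskii's theorem, this bounds the $\ell^1$ distance between the spectra of the compressions of $H$ and $H'$ to the range of $P$. By interlacing, the $i$-th eigenvalue of the second compression is at most $\lambda_i'$. This proves (\ref{lip1}).

The Landau--Kolmogorov inequality on a half-line gives
\[
\sup_{(-\infty,x]}f_t'\le C_jf_t(x)^{1-1/j}\theta^{2/j}.
\]
For large $j$, the right side is $O(N^\fc f_t(x)+N^{-10})$. Hence
\[
\vartheta_i:=\sup_{\lambda\le\lambda_i}F_+'(\lambda)\lesssim N^\fc F_+(\lambda_i)/\eps+N^{-9}.
\]
The numbers $\vartheta_i$ are nonincreasing in $i$, and $F_+(\lambda_i)-F_+(\lambda_i')\le\vartheta_i(\lambda_i-\lambda_i')_+$. Summation by parts and (\ref{lip1}) bound the sum over $i\ge2$ by $C\beta D\sum_{i\ge2}\vartheta_i$. The same argument applies to $F_-$.
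\end{proof}

We now take a Lipschitz minorant of $\Psi$ and define the tilted measure on $\cG$:
\begin{gather*}
\tilde\Psi(\sigma):=\min_{\sigma'\in\cM}\big\{\min\{\Psi(\sigma'),k^2N^\fc\}+\Lambda D(\sigma,\sigma')\big\},\\
Z_t:=\frac1{|\cG|}\sum_{\sigma\in\cG}e^{-\tilde\Psi(\sigma)},\qquad\mu_t(\sigma):=\frac{e^{-\tilde\Psi(\sigma)}}{Z_t|\cG|}.
\end{gather*}
Then $0\le\tilde\Psi\le\Psi$, and $\mu_t$ is slowly varying. By (\ref{scales}), $N^{3\fc}k^2/(N\eps)=o(\Lambda)$. So (\ref{lip2}) gives
\begin{equation}\label{agree}
\tilde\Psi(\sigma)=\min\{\Psi(\sigma),k^2N^\fc\}\quad\text{if $\sigma$ satisfies Lemma \ref{lip} with }\beta=N^{-1+\fc}.
\end{equation}

\subsection{Short cycles}

Conditioning on $\cG$ is too costly to ignore when $k$ grows slowly. The next lemma shows that the cost cancels. The counting is in the spirit of \cite{MWW}.

\begin{lemma}\label{girth}
\emph{(a)} We have $|\cM|^{-1}\sum_{\sigma\in\cM}e^{-\tilde\Psi(\sigma)}\le(1+o(1))Z_t$.

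\emph{(b)} There is a set $\cG^*\subseteq\cG$, of probability $1-o(1)$ under every slowly varying measure, with the following property. Each $\cS\subseteq\cG^*$ has an associated set $\cS^+\subseteq\cM$ with
\[
|\cS^+|/|\cM|\ge(1-o(1))|\cS|/|\cG|.
\]
Every member of $\cS^+$ is within $D$-distance $N^{2\fb}$ of $\cS$, and its unit eigenvectors have squared entries at most $N^{-0.89}$.
\end{lemma}

\begin{proof}
Put $\mathfrak m=\sum_{3\le\ell<\fg}q^\ell/(2\ell)\lesssim N^\fb$. There are at most $(nq)^\ell/(2\ell)$ possible cycles of length $\ell$, viewed as sets of pairs. Exclude the cycles shorter than $\fg$ one at a time, in order of length. Under the weight $w=e^{-\tilde\Psi}$ or $w=1$, Lemma \ref{edges} bounds the conditional probability of the next cycle by $(1+O(\fg\Lambda))n^{-\ell}$. Since $\fg\Lambda\mathfrak m\to0$,
\begin{equation}\label{remove}
\sum_\cM w\le(1+o(1))\,e^{\mathfrak m}\sum_\cG w.
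\end{equation}

Call a vertex \emph{plain} if its ball of radius $3\fg$ is a tree. Let $\cG^*$ be the set on which at most $q^{10\fg}$ vertices are not plain and Proposition \ref{local} holds with $\delta=1/20$, $\delta'=1/100$. By Lemma \ref{edges}, the expected number of cycles of length at most $6\fg+1$ is $O(q^{6\fg})$. So $\cG^*$ has probability $1-o(1)$.

Given $\sigma\in\cS$, choose $j\le N^{2\fb}$ non-backtracking walks with $\ell_1,\dots,\ell_j\in[3,\fg)$ vertices. We require their first vertices to be plain and at mutual distance at least $\frac15\log_qN$. For given lengths there are $(1-o(1))\prod_inq^{\ell_i}$ choices. If a walk enters through $a$ and leaves through $c$, switch at $(a,c)$. The result has exactly $j$ cycles shorter than $\fg$, namely the closed-up walks. It arises in at most $j!\prod_i(2\ell_in)$ ways. The set $\cS^+$ of all results therefore satisfies
\[
|\cS^+|\ge(1-o(1))|\cS|\sum_{j\le N^{2\fb}}\frac{\mathfrak m^j}{j!}=(1-o(1))\,e^{\mathfrak m}|\cS|.
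\]
Together with (\ref{remove}) for $w=1$, this gives the count in (b). Taking $\cS=\cG^*$ gives $|\cM|\ge(1-o(1))e^{\mathfrak m}|\cG|$, and (a) follows from (\ref{remove}).

For delocalization, take $\eta=N^{-0.9}$, and let $E$ be the set of the $4j$ switched half-edges. By (\ref{decay}), the entries of $T_E$ between different walks are $O(N^{-0.04})$. In each diagonal block, the only nonzero entries of $T^0$ are $T^0_{ac}=T^0_{ca}\in\{u^{\ell_i},0\}$. The corresponding block of $1-T^0_E\Delta S$ has determinant $(1-T^0_{ac})^2$, which is bounded away from $0$. As $j\le N^{0.002}$, the matrix $(1-T_E\Delta S)^{-1}$ has bounded norm. By (\ref{pert}), the entries of $T'$ and $G'$ are $O(1+j)$. This gives the eigenvector bound.
\end{proof}

\section{The loop equation under the tilted measure}\label{S5}

In Sections \ref{S5} and \ref{S6} we work under $\mu_t$ and assume, for a fixed constant $C_0$, that
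\begin{equation}\label{hyp}
Z_t\ge e^{-C_0k^2}.
\end{equation}
All estimates are uniform in such $t$. We have $\mu_t(\tilde\Psi\ge y)\le e^{C_0k^2-y}$. So Theorem \ref{Main3} and (\ref{agree}) show that w.o.p.\ $\tilde\Psi=\Psi$ at $\sigma$ and at all its free switchings. We state the results at the right edge. At the left edge they hold after changing the signs of $z$ and $H$, with the same proofs.

Put $b_0:=(q-1)^2/q=z_0^2-4$ and $k_z:=N\omega^3\gtrsim k$. Define
\begin{gather*}
\cJ(z):=\frac{2b_0}{N^2}\sum_i\frac{F_+'(\lambda_i)}{z-\lambda_i},\qquad\cE(z):=\varphi\cdot(|X|+\omega k_z^{-\fc}),\\
\cD_1:=\{z:1\le\Re z\le z_0-c_d/2,\ \omega^2k_z^{-3/5}\le\eta\le2\}.
\end{gather*}
On $\cD_1$ we have $N^{-2/3}\lesssim\eta\lesssim\omega^2$ and $|\Im m_d|\lesssim\omega$. Hence
\begin{equation}\label{phib}
\frac1{N\eta}\le\omega k_z^{-2/5},\qquad\varphi\lesssim\min\big\{(|X|+\omega)k_z^{-1/5},\ |X|+\omega k_z^{-1/5}\big\}.
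\end{equation}

\begin{proposition}\label{loop}
Uniformly for $z\in\cD_1$, we have $\cQ-\cJ=O_*(\cE)$.
\end{proposition}

\subsection{Some preliminary lemmas}

\begin{lemma}\label{stein}
Fix $z$. Let $\cP\in\mathbb C$ and $\cE_0\ge N^{-C}$ be polynomially bounded functions of $\sigma$. Suppose that
\begin{itemize}
\item[(i)] $d^2\fr{\kappa_a'e^{-\Delta\tilde\Psi}-\kappa_a}=\cP+O_*(\cE_0)$;
\item[(ii)] w.o.p., $|\Delta\cP|+|\Delta\cE_0|\le\cE_0/2$ for all free switchings;
\item[(iii)] $\varphi\,\fr{|\Delta\cP|^2+|\Delta\cE_0|^2}^{1/2}=O_*(\cE_0^2)$.
\end{itemize}
Then $\cP=O_*(\cE_0)$.
\end{lemma}

\begin{proof}
Put $\xi=\cP/\cE_0$ and $\Theta=\bar\xi(1+|\xi|^2)^r/\cE_0$. By (\ref{switch}),
\[
\E\,\Theta\fr{\kappa_a'e^{-\Delta\tilde\Psi}-\kappa_a}=-\E\fr{\Delta\Theta\cdot\kappa_a'e^{-\Delta\tilde\Psi}}.
\]
By (ii), w.o.p.\ $|\Delta\Theta|\lesssim(1+|\xi|)^{2r+1}(|\Delta\cP|+|\Delta\cE_0|)/\cE_0^2$. Using (i), (iii) and (\ref{conseq}), we obtain
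\[
\E|\xi|^2(1+|\xi|^2)^r\lesssim\E[\cR(1+|\xi|)^{2r+1}]+1
\]
for some $\cR=O_*(1)$. H\"older's inequality finishes the proof.
\end{proof}

Let $\tilde F_\pm$ be an almost analytic extension of $F_\pm'$, supported in $\{|\zeta\mp2|\le C\theta^2\eps,\ |\Im\zeta|\le\eps\}$, with $|\bar\partial\tilde F_\pm|\lesssim\theta^2k\eps^{-2}(|\Im\zeta|/\eps)^{100}$. Put
\[
\cL_\pm[\Phi]:=-\frac1\pi\int\bar\partial\tilde F_\pm(\zeta)\,\Phi(\zeta)\,d^2\zeta,\qquad\cL:=\cL_++\cL_-.
\]
The Helffer--Sj\"ostrand formula gives
\begin{equation}\label{HS}
\cL_\pm[G]=F_\pm'(H),\qquad\Delta\Psi=-\cL[L].
\end{equation}
In all our uses, the region $|\Im\zeta|<N^{-0.9}$ contributes $O(N^{-10})$ by the trivial resolvent bound, and we ignore it. The lower half-plane is handled by conjugation.

Let $z_\pm=\pm2+i\eps$ and $Y=\sqrt\eps+|X(z_+)|+|X(z_-)|$. We have $|z-\lambda|\le|\zeta-\lambda|(1+|z-\zeta|/|\Im\zeta|)$ for real $\lambda$. So on the support of $\tilde F_\pm$,
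\begin{equation}\label{compare}
\varphi(\zeta)\lesssim\frac{\theta^C\eps}{|\Im\zeta|}\varphi(z_\pm),\qquad|X(\zeta)|\lesssim\frac{\theta^C\eps}{|\Im\zeta|}Y,\qquad\varphi(z_\pm)^2\lesssim\frac Y{N\eps}.
\end{equation}
Negative powers of $|\Im\zeta|/\eps$ are absorbed by the bound on $\bar\partial\tilde F_\pm$. We also use the identity
\begin{equation}\label{rowsum}
T\mathbf 1=\frac{uq}{1-uq}\mathbf 1,
\end{equation}
whose coefficient is bounded as long as $z$ stays away from $z_0$.

\begin{lemma}\label{apriori}
We have $Y=O_*(\theta^C\sqrt\eps)$. Consequently,
\begin{equation}\label{apr}
\begin{gathered}
\varphi(z_\pm)=O_*(\theta^C\sqrt{\eps/k}),\qquad p_\pm=O_*(\theta^C),\\
\|F'(H)\|_{HS}\prec\theta^CN\sqrt{k\eps},\qquad\tr|F'(H)|\prec\theta^Ck^2/\eps.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{HS}), (\ref{conseq}) and (\ref{compare}), $\fr{|\Delta\Psi|^2}^{1/2}=O_*(\theta^Ck\sqrt{Y/(N\eps)})$. Take $z=z_\pm$. By Lemma \ref{two}, (\ref{rowsum}) and $|e^{-\Delta\tilde\Psi}-1|\lesssim|\Delta\tilde\Psi|$,
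\[
\fr{\kappa_a'e^{-\Delta\tilde\Psi}}=O_*\Big(\frac{q^\fg}N+Y\varphi+\frac{\theta^CkY}{N\eps}\Big).
\]
Recall that $1/(N\eps)=\cA\sqrt\eps/k$ and $Y\ge\sqrt\eps$. By (\ref{conseq}), condition (i) of Lemma \ref{stein} holds with $\cP=\cQ$ and $\cE_0=\theta^C\eps^{1/4}Y^{3/2}$.

Moreover, $|\Delta\cQ|+|\Delta\cE_0|\lesssim\theta^CY\max_\pm|\Delta m_N(z_\pm)|$, with the same $C$. So (ii) follows from (\ref{dm}), and (iii) follows from Lemma \ref{rho}. Thus $\cQ(z_\pm)=O_*(\cE_0)$. By (\ref{Q}), $Y^2\lesssim\eps+|\cQ(z_+)|+|\cQ(z_-)|$, which gives the bound on $Y$.

The number of eigenvalues in the support of $F_\pm'$ is $O(\theta^CN\eps|\Im m_N(z_\pm)|)=O_*(\theta^Ck)$. Since $|F'|\lesssim\theta k/\eps$, (\ref{apr}) follows.
\end{proof}

\subsection{Proof of Proposition \ref{loop}}

We apply Lemma \ref{stein} with $\cP=\cQ-\cJ$ and $\cE_0=\cE$. Any error that is $\prec\Lambda\varphi\omega$ is $O_*(\cE)$. This covers errors of size $q^\fg/N$, since $\varphi\omega\gtrsim N^{-2/3}$. By Lemma \ref{two}, (\ref{conseq}) and (\ref{phib}), condition (i) reduces to
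\begin{equation}\label{flux}
d^2\fr{T_{ac}e^{-\Delta\tilde\Psi}}=-\cJ+O_*(\cE).
\end{equation}

\paragraph{Step 1}
We linearize the weight. Put
\[
V_\pm:=(1\mp q^{-1/2}S)U,\qquad M_\pm:=b_0^{-1/2}V_\pm F_\pm'(H)V_\pm^{\mathsf T},\qquad M:=M_++M_-,
\]
and $\hat\kappa_a:=2\cL[\kappa_a]$. For a free pair, the first term of (\ref{TG}) has no cross entries, and the four cross entries of $G$ are $O(\rho)$. On the support of $\tilde F_\pm$ we have $m=\pm1+O(\theta\sqrt\eps)$. So there
\[
T_{ac}=b_0^{-1/2}(V_\pm GV_\pm^{\mathsf T})_{ac}+O(\theta\sqrt\eps\,\rho).
\]
By (\ref{HS}) and Lemma \ref{two}, $\Delta\Psi$ equals $2(M_{ac}+M_{\bar a\bar c})-\hat\kappa_a-\hat\kappa_c$ plus $\cL$ applied to a function of size $O((|X|+\theta\sqrt\eps+\rho)\rho)$.

For all pairs, define
\[
R_{ac}:=\mathbf 1_{\rm free}\,e^{-\Delta\tilde\Psi}-1+2(M_{ac}+M_{\bar a\bar c})-\hat\kappa_a-\hat\kappa_c.
\]
By Lemmas \ref{rho} and \ref{apriori} and (\ref{compare}), $\fr{|\Delta\Psi|^2}\prec\theta^Ck\eps$. The same results give
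\[
\fr{|R_{ac}|}\prec\theta^Ck\eps,\qquad\av{|\hat\kappa|}\prec\theta^C\sqrt{k\eps}\le\Lambda.
\]
By delocalization and (\ref{apr}), $\|M\|_{\max}\prec\theta^Ck^2/(N\eps)$, so $\|M\|_{\max}\le\Lambda$ w.o.p. Hence
\[
|R_{ac}|\lesssim\Lambda+|\hat\kappa_a|+|\hat\kappa_c|+\mathbf 1_{\rm not\ free}.
\]

We claim that $\av{|T_{ac}R_{ac}|}\prec\Lambda\varphi\omega$. Pairs with $q^{\dist(a,c)}\ge N\omega$ are free, and satisfy $|T_{ac}|\prec\varphi$ by (\ref{offdiag}). They contribute $\prec\varphi\theta^Ck\eps\le\Lambda\varphi\omega$, by (\ref{scales}). For fixed $a$, the sum of $|T_{ac}|/n$ over the remaining $c$ is $\prec\varphi\omega+\sqrt{\omega/N}\lesssim\varphi\omega$, again by (\ref{offdiag}). So the remaining pairs contribute $\prec\varphi\omega(\Lambda+\av{|\hat\kappa|})+q^\fg/N$. This proves the claim.

\paragraph{Step 2}
We evaluate the linear terms. By (\ref{rowsum}), $\av{T_{ac}(1+\hat\kappa_a+\hat\kappa_c)}\prec1/N$. What remains is $-2n^{-2}\tr T(M+SMS)$. The first term of (\ref{TG}), and also $M_-$, contribute $O(N^{-2}\tr|F'(H)|)\prec1/N$.

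With $u_+=q^{-1/2}$, we have
\[
V^{\mathsf T}V_+=d(1+uu_+)-(u+u_+)A,\qquad V^{\mathsf T}SV_+=(1+uu_+)A-d(u+u_+).
\]
On the eigenvectors of $H$ in the support of $F_+'$, these act as $b_0+O(\omega)$ and $O(\omega)$, respectively. Also $\sqrt q(1-u^2)=b_0^{1/2}+O(\omega)$. Therefore the contribution of $M_+$ is
\[
-\cJ/d^2+O\big(\omega N^{-2}\|F'(H)\|_{HS}\|G\|_{HS}\big).
\]
By (\ref{apr}), the error is $\prec\theta^C\sqrt{k\eps}\,\varphi\omega\le\Lambda\varphi\omega$. This proves (\ref{flux}).

\paragraph{Step 3}
We check (ii) and (iii). By (\ref{dm}) and (\ref{phib}),
\[
|\Delta\cQ|+|\Delta\cE|\lesssim(|X|+\omega)|\Delta m_N|.
\]
For $\cJ$ we use the representation
\[
\cJ=\frac{2b_0}N\cL_+\Big[\frac{m_N(\zeta)-m_N(z)}{z-\zeta}\Big],\qquad\int\frac{|\bar\partial\tilde F_+|}{|z-\zeta|}\Big(\frac\eps{|\Im\zeta|}\Big)^2d^2\zeta\lesssim\frac{\theta^Ck}{\omega^2}.
\]
With (\ref{dm}) and $k/N\asymp\eps^{3/2}$, this gives $|\Delta\cJ|\lesssim\theta^C\tau\omega/(N\eta)$. Altogether $|\Delta\cP|+|\Delta\cE|\lesssim\theta^C\tau k_z^\fc\,\cE$. Since $\fc$ is small, (ii) holds.

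On the support of $\tilde F_+$ we have $\varphi(\zeta)\lesssim\theta^C\omega^2\varphi(z)/|\Im\zeta|$. So Lemma \ref{rho} gives
\[
\fr{|\Delta\cP|^2+|\Delta\cE|^2}^{1/2}=O_*\Big(\theta^C\varphi\Big[\frac{|X|+\omega}{N\eta}+\frac\eps k\Big]\Big).
\]
By (\ref{phib}), $\theta^C$ times the bracket is $O((|X|+\omega k_z^{-\fc})^2)$. This is (iii).\qed

\medskip
Put $\iota=\fc/10$ and $\cD_2=\{z:3/2\le\Re z\le z_0-c_d,\ \omega^2k_z^{-0.58}\le\eta\le1\}$.

\begin{corollary}\label{uniform}
With probability $1-O(1/k)$, we have $|\cQ-\cJ|\le k_z^\iota\cE$ for all $z\in\cD_2$.
\end{corollary}

\begin{proof}
For $z\in\cD_2$, the disc of radius $\eta k_z^{-\fc}$ about $z$ lies in $\cD_1$ and has area at least $\omega^4k_z^{-2}$. On this disc $\cE\lesssim\cE(z)$, because $|\partial_zX|\lesssim(|X|+\omega)/\eta$. The function $\cQ-\cJ$ is holomorphic. So the sub-mean inequality gives
\[
\sup_{\cD_2}\Big|\frac{\cQ-\cJ}{k_z^\iota\cE}\Big|^r\lesssim\int_{\cD_1}\Big|\frac{\cQ-\cJ}\cE\Big|^r\,\frac{k_z^{2-r\iota}}{\omega^4}\,d^2z.
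\]
For large $r$, Proposition \ref{loop} and a sum over dyadic values of $\omega$ bound the expectation by $O(1/k)$.
\end{proof}

\section{Edge rigidity and the limiting pressure}\label{S6}

Let $\cB$ be the event on which the following hold: Proposition \ref{local} with $\delta=1/20$, the gap of Lemma \ref{gap}, Corollary \ref{uniform} at both edges, $\Psi=\tilde\Psi\le(C_0+1)k^2$, and $p_\pm\le k^{1/10}$. Then $\mu_t(\cB^c)=O(1/k)$. The arguments in this section are deterministic on $\cB$. We omit the subscript $+$ from $p,h,e$ and $f_t$.

\begin{proposition}\label{rigid}
On $\cB$, if $e<\infty$ then $\lambda_2\le2+(e_N+t+2r_0)\eps$. If $F_+\equiv0$, then $\lambda_2\le2+\eps$.
\end{proposition}

\begin{proposition}\label{pressure}
Let $f=h$ on $(-\infty,e]$ and $f=\infty$ on $(e,\infty)$, and define $\fp$ by (\ref{rate}). Uniformly on $\cB$, we have $p=\fp(f(\cdot-t))+o(1)$.
\end{proposition}

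\subsection{The rescaled equation}

Let $\nu_N=k^{-1}\sum_i\delta_{(\lambda_i-2)/\eps}$ and $\pi_N=f_t'\,\nu_N$, so that $\pi_N$ has mass $p$. Put
\[
\s_N(w):=\frac{m_d(2)-m_N(2+\eps w)}{\cA\sqrt\eps}=\text{const}+\int\frac{\nu_N(dx)}{x-w}.
\]
Here $m_d(2)=q/(q-1)$. From (\ref{Q}),
\[
\cQ=b_0(m_N-m_d(2))^2-(z-2)\big((z+2)m_N^2+(d-2)m_N\big),
\]
and $4m_d(2)^2+(d-2)m_d(2)=b_0\cA^2$. Divide the bound of Corollary \ref{uniform} by $b_0\cA^2\eps$ and use (\ref{phib}). For each fixed $c>0$, on $\{c(1+|w|)\le\Im w,\ |w|\le N^{1/10}\}$ we obtain
\begin{equation}\label{scaled}
\s_N(w)^2=w+2\int\frac{\pi_N(dx)}{w-x}+o(1)\cdot\big(1+|w|+|\s_N(w)|^2\big).
\end{equation}

\begin{lemma}\label{pbound}
On $\cB$ we have $p\lesssim1$.
\end{lemma}

\begin{proof}
By construction $|x|f_t'\lesssim f_t'+f_t$. Hence $\int|x|\,d\pi_N\lesssim p+\Psi/k^2\lesssim p+1$. Suppose that $y=\sqrt{2p}$ is large. At $w=iy$ and at $w=2iy$, the main term of (\ref{scaled}) is $w+2p/w+O(1)$. Thus
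\[
\s_N(iy)^2=O(1)+o(y),\qquad\s_N(2iy)^2=\tfrac32iy+O(1)+o(y).
\]
Since $\Im\s_N>0$, the second relation gives $\Im\s_N(2iy)\gtrsim\sqrt y$. But $\Im\s_N(2iy)\le2\Im\s_N(iy)$, which contradicts the first relation.
\end{proof}

\subsection{Proof of Proposition \ref{rigid}}

Let $e<\infty$, and fix $x$ between the claimed bound and $z_0-c_d$. We show that $x$ is not an eigenvalue. Let $\omega_0,k_0$ be the values of $\omega,k_z$ at $z=x$, and put
\[
\eta_*:=\omega_0^2k_0^{-0.55},\qquad\eta_1:=\max\{\eps,\eta_*\},\qquad\Upsilon:=\omega_0+\theta\sqrt\eps.
\]
The points $z=x+i\eta$ with $\eta\in[\eta_*,1]$ lie in $\cD_2$, and $\omega\asymp\omega_0$ for $\eta\le\eta_1$.

\paragraph{Step 1}
For $\eta\in[\eta_1,1]$ we have $|z^2-4|^{1/2}\asymp\omega$. Also $|\cJ|\lesssim\eps^2p/\eta\lesssim\eps$ by Lemma \ref{pbound}. So
\[
|X|\cdot\big|(z_0^2-z^2)X-d\sqrt{z^2-4}\big|\lesssim\eps+k_z^{\iota-1/5}(|X|+\omega)^2.
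\]
At $\eta=1$ we have $X=O(\tau)$. While $\omega\ge C\sqrt\eps$, continuity keeps $X$ on the small branch of this inequality. When $\omega\le C\sqrt\eps$, both branches are $O(\sqrt\eps)$. Hence
\begin{equation}\label{X1}
|X|\lesssim\sqrt\eps+\omega k_z^{-1/6}\qquad\text{for }\eta\in[\eta_1,1].
\end{equation}

\paragraph{Step 2}
We show by continuity that $|X|\le k_0^{-2\iota}\Upsilon$ for $\eta\in[\eta_*,\eta_1]$. First note that
\begin{equation}\label{room}
r_0^{-2}\sqrt\eps+\omega_0k_0^{-1/6}=o(k_0^{-2\iota}\Upsilon).
\end{equation}
Indeed, if $k_0\le k^2$ then $k_0^{2\iota}\le\theta^{2/5}$. Otherwise $\sqrt\eps\lesssim\omega_0k_0^{-1/6}$. So the claim holds at $\eta_1$ by (\ref{X1}).

Assume the claim on $[\eta,\eta_1]$. There $|\cQ-\cJ|\lesssim k_0^{-\iota}\Upsilon\varphi$. The polynomial $\cQ$ in $(z,m_N)$ has real coefficients and is quadratic in $m_N$. Its derivative in $m_N$ is $-d\sqrt{z^2-4}+O(|X|)$. Taking imaginary parts, we get
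\begin{equation}\label{star}
\big(d\Re\sqrt{z^2-4}-C|X|\big)|\Im m_N|+\frac{2b_0}{N^2}\sum_i\frac{\eta F_+'(\lambda_i)}{|z-\lambda_i|^2}\lesssim\eta+k_0^{-\iota}\Upsilon\varphi.
\end{equation}
Here $\Re\sqrt{z^2-4}\ge0$ and $F_+'\ge0$. There are two cases.

If $x\ge2+\theta^2\eps$, then $\Re\sqrt{z^2-4}\gtrsim\omega_0\asymp\Upsilon$.

If $x<2+\theta^2\eps$, then $\Upsilon\asymp\theta\sqrt\eps$ and $\eta_1=\eps$. Moreover $F_+'\ge\theta k/\eps$ within distance $r_0\eps$ of $x$. By (\ref{X1}), $|\Im m_N(x+i\eps)|\lesssim\sqrt\eps$. So the eigenvalues outside that window contribute $O(r_0^{-2}\eta/\sqrt\eps)$ to $|\Im m_N(z)|$. The second term in (\ref{star}) is therefore at least $c\Upsilon(|\Im m_N|-Cr_0^{-2}\eta/\sqrt\eps)$.

In both cases we use $\varphi\lesssim|\Im m_N|+1/(N\eta)+\eta/\omega_0$ and conclude that
\begin{equation}\label{imb}
|\Im m_N|\lesssim\frac{r_0^{-2}\theta\eta}\Upsilon+\frac{k_0^{-\iota}}{N\eta}.
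\end{equation}
If $\eta<\eta_1$, then $\eta_1=\eps$. Integrating $|\partial_\eta m_N|\le|\Im m_N|/\eta$ gives
\[
|X(x+i\eta)-X(x+i\eps)|\lesssim r_0^{-2}\sqrt\eps+\omega_0k_0^{-0.45}.
\]
By (\ref{X1}) and (\ref{room}), this improves the assumed bound. So (\ref{imb}) holds down to $\eta_*$, where it gives
\[
N\eta_*|\Im m_N|\lesssim r_0^{-2}\theta k_0^{-0.1}+k_0^{-\iota}=o(1).
\]
An eigenvalue at $x$ would make the left side at least $1$.

\medskip
Finally, let $F_+\equiv0$ and $x\ge2+\eps$. Then $\cJ=0$, and Step 1 gives $|X|\lesssim\omega k_z^{-1/6}$ for all $\eta\in[\eta_*,1]$. We have $\Re\sqrt{z^2-4}\gtrsim\omega_0$ at $\eta_*$. So (\ref{star}) with $\Upsilon=\omega_0$ gives the same conclusion.\qed

\subsection{Proof of Proposition \ref{pressure}}

The function $t\mapsto\fp(f(\cdot-t))$ is continuous. So it suffices to identify the limit of $p$ along any sequence of points of $\cB$ on which $t$ and $p$ converge. Write $h_t=h(\cdot-t)$ and $e_t=e+t$.

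By Lemma \ref{pbound} and (\ref{scaled}), $\s_N$ is locally bounded in the upper half-plane. Along a subsequence $\s_N\to\s$ with $\Im\s\ge0$, and $\nu_N$ converges vaguely to the Nevanlinna measure $\nu$ of $\s$. By Proposition \ref{rigid}, $\nu$ is supported in $(-\infty,e_t]$, and $\pi_N$ converges to
\[
\pi_\infty=h_t'\nu+\alpha_0\delta_{e_t},\qquad\alpha_0\ge0.
\]
Here $\alpha_0=0$ if $e=\infty$. The measure $\pi_\infty$ has compact support and mass $p$, and
\begin{equation}\label{limit}
\s(w)^2=w+2\int\frac{\pi_\infty(dx)}{w-x}.
\end{equation}
We solve this equation by the classical one-cut method.

\paragraph{Step 1}
We show that $\supp\nu=(-\infty,b]$ with $b\le0$. Near the real axis, (\ref{limit}) gives $\s=O((\Im w)^{-1/2})$ locally, so $\nu$ has no atoms. Call a real point \emph{regular} unless it equals $e_t$ and $\alpha_0>0$.

Expand $(\s(w)+h_t'(x))^2$ at $w=x+iy$, using (\ref{limit}). Near a regular point, the singular parts combine into
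\[
2\int\frac{h_t'(x')-h_t'(x)}{w-x'}\,\nu(dx'),
\]
whose integrand is bounded. So the square converges locally uniformly, as $y\downarrow0$, to a real continuous function. It follows that $\s$ extends continuously to the regular points. At regular points of $\supp\nu$ we have $\Re\s=-h_t'$. At regular boundary points of $\supp\nu$ we have $\s=-h_t'$. On each interval outside $\supp\nu$, the function $\s$ is real and strictly increasing.

By (\ref{limit}), $\supp\nu$ is bounded above and unbounded below. Let $b$ be its maximum. If $\alpha_0>0$, then $b=e_t$ and $\s(b+)=-\infty$. If $\alpha_0=0$, then $\s(b+)=-h_t'(b)\le0$. On $(b,\infty)$ the function $\s$ is increasing and $\s(x)^2\ge x$. If $b$ were positive, this would force $\s(b+)\ge\sqrt b$. Hence $b\le0$, and $h_t$ is convex on $(-\infty,b]$.

Suppose that $\supp\nu$ has a gap below $b$. Both ends of the gap are regular, since otherwise $e_t$ would be an isolated point of $\supp\nu$, and hence an atom. Then $\s+h_t'$ is strictly increasing in the gap and vanishes at both ends. This is impossible.

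\paragraph{Step 2}
Consider
\[
R(w):=\frac{\s(w)}{\sqrt{w-b}}+\frac1\pi\int_{-\infty}^b\frac{h_t'(x)\,dx}{(w-x)\sqrt{b-x}}.
\]
By Step 1, $R$ has real continuous boundary values on $\R\setminus\{b\}$, so it extends by reflection. It is $O(1/|\Im w|)$ near $b$ and tends to $1$ at infinity. Thus $R=1-\alpha/(w-b)$. The behavior of $\s$ at $b+$ shows that $\alpha=0$ if $\alpha_0=0$, and that $\alpha>0$ otherwise.

Define
\[
J(b):=\frac1\pi\int_0^\infty h_t(b-\xi^2)\,d\xi=\frac1\pi\int_{-\infty}^bh_t'(x)\sqrt{b-x}\,dx.
\]
Expanding at infinity gives
\[
\s(w)=\sqrt{w-b}\,\Big(1-\frac{\alpha+2J'(b)}{w-b}+\frac{J(b)}{(w-b)^2}+O(w^{-3})\Big).
\]
By (\ref{limit}), $\s^2=w+2p/w+O(w^{-2})$. Comparing coefficients, we find
\[
\frac b4+J'(b)=-\frac\alpha2,\qquad p=\frac{b^2}8+J(b).
\]
The function $b^2/8+J(b)$ is convex on $(-\infty,0]$ and increasing on $[0,\infty)$. Its derivative at $b$ is nonpositive, and is zero unless $b=e_t$. So $b$ minimizes it over $(-\infty,e_t]$, and $p=\fp(f(\cdot-t))$.\qed

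\section{Proof of the large deviation estimates}\label{S7}

\subsection{The partition function}

\begin{proposition}\label{free}
Let $h_\pm,e_\pm$ be as in Section \ref{tilts}, and let $f_\pm$ be as in Proposition \ref{pressure}. Then
\[
\log Z_0=-k^2\big(I(f_+)+I(f_-)+o(1)\big).
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{rigid} with $F\equiv0$, that is, to the uniform measure on $\cG$. With probability $1-o(1)$, all nontrivial eigenvalues lie in $[-2-\eps,2+\eps]$. On this event $\Psi=0$ at $t=t_0$. So $Z_{t_0}\ge1/2$.

Take $C_0=I(f_+)+I(f_-)+1$. The function $Z_t$ is continuous and nondecreasing in $t$. The function $\tilde\Psi$ is Lipschitz in $t$ with a polynomial constant. When (\ref{hyp}) holds, (\ref{agree}) shows that w.o.p.\ $\tilde\Psi=\Psi$ in a neighborhood of $t$. So, for almost every such $t$,
\[
\frac d{dt}\log Z_t=k^2\,\E_{\mu_t}(p_++p_-)+o(1).
\]
By (\ref{apr}), the event $\cB^c$ contributes $O(\theta^Ck^{-1/2})=o(1)$ to the expectation. Proposition \ref{pressure} therefore gives
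\[
k^{-2}\frac d{dt}\log Z_t=\fp(f_+(\cdot-t))+\fp(f_-(\cdot-t))+o(1),
\]
uniformly in $t$. Integrate downward from $t_0$. The result stays strictly above the threshold in (\ref{hyp}), so (\ref{hyp}) holds on all of $[0,t_0]$. Finally, $\fp(f_\pm(\cdot-t))=0$ for $t\ge t_0$.
\end{proof}

\subsection{Proof of Theorem \ref{Main1}}

Let $\Xi$ be the exponent in the theorem, so that we must estimate $\E e^{-\Xi}$. The minimum in (\ref{rate}) is attained at some $b\le0$. So $I(f)$ depends only on the restriction of $f$ to $(-\infty,0]$. It is continuous under uniform approximation of $h$ by functions that vanish on a common half-line. By mollifying small translates of $h$ and flattening them beyond $2$, we obtain functions of the type in Section \ref{tilts} that approximate $h$ on $(-\infty,2]$. They can be chosen below $h$ everywhere, or above $h$ on $(-\infty,2]$.

\paragraph{Upper bound}
Take the approximations from below, $e_N=e$ and $t=0$. Then $\tilde\Psi\le\Psi\le\Xi$ on all of $\cM$. By Lemma \ref{girth}(a), $\E e^{-\Xi}\le(1+o(1))Z_0$. Apply Proposition \ref{free} and let the approximations converge.

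\paragraph{Lower bound}
Replace $e_\pm$ by $\min\{e_\pm,1\}$. This can only increase $\Xi$, and does not change $I(f_\pm)$. Take the approximations from above, $e_N=e-3r_0$ and $t=0$. By Proposition \ref{rigid}, on $\cB$ we have
\[
\lambda_2\le2+(e_+-r_0)\eps,\qquad-\lambda_N\le2+(e_--r_0)\eps.
\]
On $\cB$ we also have $\Psi=\tilde\Psi\lesssim k^2$. By the pigeonhole principle there are $\psi\lesssim k^2$ and $\cS\subseteq\cB\cap\cG^*$ such that $\psi\le\Psi\le\psi+1$ on $\cS$ and $\mu_0(\cS)\gtrsim k^{-2}$. Thus
\[
|\cS|/|\cG|\gtrsim k^{-2}e^\psi Z_0.
\]

Let $\cS^+$ be given by Lemma \ref{girth}(b). Apply Lemma \ref{lip} to a member of $\cS^+$, with $\beta=N^{-0.89}$, and to a nearby member of $\cS$. By (\ref{lip1}), the values of $\lambda_2$ and $-\lambda_N$ on $\cS^+$ exceed the bounds above by $O(N^{-0.88})=o(r_0\eps)$ at most. So both hard walls are respected, and $\Xi\le\Psi$ on $\cS^+$. By (\ref{lip2}), $\Psi\le\psi+o(k^2)$ on $\cS^+$. Hence
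\[
\E e^{-\Xi}\ge e^{-\psi-o(k^2)}\,|\cS^+|/|\cM|\ge e^{-o(k^2)}Z_0.
\]
Apply Proposition \ref{free} and let the approximations converge.\qed

\subsection{Proof of Theorem \ref{Main2}}

Take $k=s^{3/2}$. Then (\ref{range}) holds and $\eps=s(\cA N)^{-2/3}$. Let $f=0$ on $(-\infty,-1]$ and $f=\infty$ elsewhere. Then $\fp(f(\cdot-t))=(1-t)_+^2/8$, so $I(f)=1/24$. Apply Theorem \ref{Main1} with $(f_+,f_-)$ equal to $(f,0)$, $(0,f)$ and $(f,f)$.\qed

\end{document}
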